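\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\mcg}{{\rm Mod}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\newtheorem{main}{Theorem}
\newtheorem{prop}[main]{Proposition}
\newtheorem{lemma}[main]{Lemma}
\newtheorem{defi}[main]{Definition}

\title{Surface bundles, negative curvature, and purely pseudo-Anosov groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct closed surface bundles over surfaces which carry Riemannian metrics of negative sectional curvature. The curvature can be pinched arbitrarily close to $-1$. The bundles are obtained by capping off the cusps of real hyperbolic $4$-orbifolds with a sparse singular locus, and these orbifolds are found with the help of $p$-adic representations. The same construction virtually embeds a family of right-angled Coxeter groups into mapping class groups as convex cocompact subgroups. We deduce that a purely pseudo-Anosov free group of finite rank need not be convex cocompact, which answers a question of Farb and Mosher.
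\end{abstract}

\tableofcontents

\section{Introduction}

A {\it surface bundle over a surface} is a closed $4$-manifold $X$ which fibers smoothly over a closed oriented surface $B$, with fiber a closed oriented surface $S$. When $S$ has genus at least $2$, the bundle is determined by its monodromy $\pi_1(B)\to\mcg(S)$. One dimension lower, Thurston proved that a surface bundle over the circle is hyperbolic as soon as its monodromy is pseudo-Anosov. It is a long-standing question whether a surface bundle over a surface can be negatively curved; see~\cite{FM,Kap,Reid} for discussions.

The known results on the curvature of these manifolds are mostly restrictions. Kapovich and Leeb found bundles with no metric of nonpositive curvature~\cite{KLe}, and no bundle is complex hyperbolic~\cite{Kap}. Llosa Isenrich and Py proved that if $\pi_1(X)$ is a ${\rm CAT}(0)$ group, then the monodromy is injective or has finite image, and they asked for further restrictions~\cite{LP}. They also pointed out that the Atiyah--Kodaira bundles carry locally ${\rm CAT}(0)$ metrics. Those metrics are singular, and Stadler has found an obstruction to smoothing metrics of this kind~\cite{Sta}. In the positive direction, Kent and Leininger constructed atoroidal bundles~\cite{KL2}. Dowdall, Durham, Leininger, Russell and Sisto recently gave hierarchically hyperbolic examples with injective monodromy~\cite{DDLRS}. To our knowledge, the literature contains no bundle with infinite monodromy which is known to carry a Riemannian metric of nonpositive curvature.

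\medskip
\noindent{\bf Convention.} A {\it surface group} is the fundamental group of a closed oriented surface of genus at least $2$. For groups, {\it hyperbolic} means Gromov hyperbolic.
\medskip

Our first result shows that negative curvature does occur.

\begin{main}\label{thA}
For every $\varepsilon>0$ there is a surface bundle over a surface, with base and fiber of genus at least $2$, which carries a smooth Riemannian metric whose sectional curvatures all lie in $[-1-\varepsilon,-1]$.
\end{main}

It is conjectured that no such bundle has constant curvature $-1$~\cite{Reid}. By Theorem~\ref{thA}, this conjecture cannot be proved by an argument which only uses pinching.

The second part of the article concerns subgroups of mapping class groups. The following notion is due to Farb and Mosher~\cite{FM}. We state it in the equivalent form found in~\cite{Ham,KL1}.

\begin{defi}
A finitely generated subgroup of $\mcg(S)$ is convex cocompact if its orbit map to the curve graph of $S$ is a quasi-isometric embedding.
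\end{defi}

If an extension of a group by $\pi_1(S)$ is hyperbolic, then its monodromy has finite kernel and convex cocompact image~\cite[Theorem 1.2]{FM}. A torsion-free convex cocompact group is {\it purely pseudo-Anosov}: all its nontrivial elements are pseudo-Anosov. Farb and Mosher asked whether the converse holds for free groups of finite rank~\cite[Question 1.5]{FM}. It does hold for undistorted subgroups~\cite{BBKL}, and inside several natural subgroups of $\mcg(S)$~\cite{DKL,KMT}. We show that it fails in general.

\begin{main}\label{thB}
For some closed surface $S$, the group $\mcg(S)$ contains a free subgroup of finite rank which is purely pseudo-Anosov but not convex cocompact. This subgroup is the kernel of a surjection from a convex cocompact subgroup onto $\Z$.
\end{main}

We deduce this from the next statement, in which $W_L$ denotes the right-angled Coxeter group defined by a graph $L$ (adjacent vertices commute).

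\begin{main}\label{thC}
Let $L$ be a finite induced subgraph of the curve graph of the five-punctured sphere. Then a finite index subgroup of $W_L$ embeds as a convex cocompact subgroup in the mapping class group of a closed surface.
\end{main}

Let us outline the proof of Theorem~\ref{thA}. The complement of suitable tori in a product of two surfaces is real hyperbolic. This was observed by Martelli~\cite{Mar}, and we use an orbifold version in which the fiber has cone points of order $2$. Twisted Dehn fillings of this complement are again bundles. Their monodromy is generated by powers of twists, as in~\cite{BM,CLM}, and they contain flat tori. To remove the tori, we pass to a finite orbifold cover whose singular locus enters {\it every} cusp, and then forget the orbifold structure. Each cusp can now be closed up with $S^1\times B^3$. If the sheets of the singular locus are far apart, the metric can be smoothed by the methods of Gromov and Thurston~\cite{GT} and of Farrell and Jones~\cite{FJ}. The main point is to find covers whose singular locus is sparse and yet enters all the cusps. We get them from actions by homographies on $\Z_p$, using $p$-adic interpolation of powers in the manner of Skolem.

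Section~\ref{sgroups} introduces the groups that we use, and Section~\ref{scovers} constructs the covers. Theorem~\ref{thA} is proved in Section~\ref{smetric}, and Theorems~\ref{thB} and~\ref{thC} in Section~\ref{shyp}. These two sections do not depend on each other. Section~\ref{sremarks} collects some consequences and the limits of the method.

\section{Drilling and twisting}\label{sgroups}

In this section we attach to a graph $L$ a group $\Gamma$, which plays the role of the fundamental group of the complement of the tori. We then describe its fillings.

\subsection{Arcs, lines and regions}

Let $\mathsf P\subset\Hy^2$ be a regular right-angled pentagon. Its double $O=\Hy^2/\pi_0$ is a sphere with five cone points of order $2$. An {\it arc} is an embedded geodesic segment of $O$ joining two distinct cone points and avoiding the others. Taking the boundary of a regular neighborhood identifies arcs with the vertices of the curve graph of the five-punctured sphere. Two vertices are adjacent exactly when the arcs are disjoint.

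We fix a finite induced subgraph $L$ {\it which contains the five sides of $\mathsf P$}. Let $L^+$ consist of the arcs of $L$ and of the arcs which are disjoint from at least two arcs of $L$. The preimage in $\Hy^2$ of an arc $a\in L^+$ is a union of disjoint complete geodesics, the {\it lines of type $a$}. For $a\in L$, the components of the complement of these lines are the {\it regions of type $a$}. If a region meets a line and their types are disjoint, the region contains the line.

Two regions {\it commute} if they intersect and their types are disjoint. Two distinct regions which do not commute are {\it independent}. We write $S_\ell$ for the set of regions whose closure contains the line $\ell$.

\begin{lemma}\label{regions}
The curve graph has no triangle, and two distinct arcs have at most one common neighbor. In particular $L^+$ is finite. Moreover, the following holds for independent regions $U,U'$.
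\begin{enumerate}
\item The set $\overline U\cap\overline{U'}$ contains at most one complete geodesic. If there is one, it is a line, which we denote by $\ell(U,U')$.
\item If $\ell=\ell(U,U')$ exists, every region commuting with $U$ and $U'$ belongs to $S_\ell$. Otherwise at most one region commutes with both.
\end{enumerate}
\end{lemma}
\pf Three disjoint arcs would have six endpoints. Let $a\neq a'$ be arcs which meet. The components of $O-(a\cup a')$ are discs. None contains three cone points, since $a$ and $a'$ would then be isotopic. At most one contains two, and it contains a single arc. This proves the first assertions.

If $U,U'$ have these types $a,a'$ and their closures meet, then $U\cap U'$ is the universal cover of one of these discs. It is bounded, or it lies at bounded distance from a line contained in it, whose type is the common neighbor of $a$ and $a'$. If $U,U'$ have the same type, their closures can only meet along a common boundary line. If their types are disjoint, so are their closures. This gives (1).

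For (2), let $V$ commute with $U$ and $U'$. Suppose first that $U,U'$ have the same type. Then $V$ contains every line of that type which separates them, in particular $\ell(U,U')$ if it exists. Two distinct such regions $V,V'$ are independent. If there are two, then by (1) there is only one separating line, and $\ell(U,U')$ exists.

Suppose now that the types differ. The type $b$ of $V$ is their common neighbor. Two distinct such regions $V,V'$ are separated by a line of type $b$, which lies in $U\cap U'$. If $\ell(U,U')$ exists, it has type $b$, and any other line of type $b$ separating it from $V$ would also lie in $U\cap U'$. So it bounds $V$.\eop

We will use the following observation twice. Consider the group
\begin{equation}\label{pres}
\langle r_1,\ldots,r_{2m}\mid r_i^2,\ r_1\cdots r_{2m}\rangle,\qquad m\ge2.
\end{equation}
Given integers $a_1,\ldots,a_{2m-1}$, with alternating sum $a_{2m}$, it acts on $\Z$ by
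\begin{equation}\label{affine}
r_i(x)=a_i-x.
\end{equation}
A product of a conjugate of $r_i$ and a conjugate of $r_j$ acts as the translation by a linear form in $a_1,\ldots,a_{2m-1}$. This form is congruent to $a_i+a_j$ modulo $2$, so {\it it is nonzero when $i\neq j$}.

\begin{lemma}\label{precover}
There is a finite index subgroup $\pi<\pi_0$ such that $F=\Hy^2/\pi$ is a sphere with an even number $2m\ge6$ of cone points, and such that the stabilizer $D_\ell<\pi$ of every line $\ell$ is infinite dihedral.
\end{lemma}
\pf The second condition says that each component of the preimage in $F$ of an arc of $L^+$ is a segment joining two distinct cone points. Forget one cone point $o$ of $O$, and let $\pi_0$ act on $\Z/q\Z$ through~\eqref{affine} with $m=2$. Choose the $a_i$ generic and $q$ a large prime. For each arc of $L^+$ not ending at $o$, the corresponding primitive translation acts as a $q$-cycle, so the arc lifts to one segment. The cover is unramified over $o$, so the other arcs also lift to segments.

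This cover is a sphere with $q+4$ cone points. Each of them is an endpoint of at most $|L^+|$ segments. Hence some two of them are not joined by a segment. Take the double cover branched at these two points.\eop

\subsection{The group $\Gamma$}

Let $\widetilde W$ be the right-angled Coxeter group with one generator $e_U$ for each region $U$, where $e_U$ and $e_V$ commute when $U$ and $V$ do. Set
$$G=\widetilde W\rtimes\pi,\qquad ge_Ug^{-1}=e_{gU}.$$
Killing $\pi$ and sending each region to its type defines a surjection $G\to W_L$. Let $\Delta$ be its kernel. A half-turn in $D_\ell$ exchanges the two sides of $\ell$, so $\pi$ is transitive on the regions of each type. Thus $\Delta$ is the normal closure of $\pi$. The commutator subgroup $Q<W_L$ is torsion-free and has finite index. We let $\Gamma<G$ be its preimage.

Every finite subgroup of $\Gamma$ is conjugate in $G$ to a subgroup of $\pi$, and so has order at most $2$. Indeed, it preserves a cube in the Davis complex of $\widetilde W$. It is therefore conjugate into $A\rtimes{\rm Stab}_\pi(A)$ for a finite special subgroup $A<\widetilde W$, and $A$ injects into $W_L/Q$.

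For a line $\ell$, let $P_\ell<G$ be generated by $D_\ell$ and the $e_U$ with $U\in S_\ell$. Put $\Pi_\ell=P_\ell\cap\Delta$, and let $c_\ell$ generate the translations of $D_\ell$. The set $S_\ell$ contains one region for each arc of $L$ disjoint from the type of $\ell$. If this type is in $L$, then $S_\ell$ also contains the two regions $U,U'$ bounded by $\ell$, and we set $\mu_\ell=e_Ue_{U'}$. It follows that
$$P_\ell\cap\Gamma=\Phi_\ell\times\Pi_\ell,$$
with $\Phi_\ell$ free of finite rank. If the type of $\ell$ is in $L$, then $\Pi_\ell\simeq\Z^2\rtimes\{\pm1\}$, where $\Z^2$ has basis $\mu_\ell,c_\ell$. Otherwise $\Pi_\ell=D_\ell\simeq\Z\rtimes\{\pm1\}$.

\begin{prop}\label{relhyp}
The group $G$ is hyperbolic relative to the conjugates of the groups $P_\ell$. Hence $\Gamma$ is hyperbolic relative to its intersections with these conjugates.
\end{prop}

We prove this in Section~\ref{srelhyp}. In the case needed for Theorem~\ref{thA}, $G$ is a lattice in ${\rm Isom}(\Hy^4)$ with cusp groups $P_\ell$ (Section~\ref{stop}), so the statement is classical.

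\subsection{Fillings}

Let $U$ be a region of type $a$. The product of the half-twists about the segments of $F$ lying over $a$ induces, for a base point in $U$, an automorphism $\tau_U$ of $\pi$. Its powers are given by the usual earthquake formula
\begin{equation}\label{quake}
\tau_U^N(g)=c_{\ell_1}^N\cdots c_{\ell_r}^N\,g.
\end{equation}
Here $\ell_1,\ldots,\ell_r$ are the lines of type $a$ crossed on the way from $U$ to $gU$, and each $c_{\ell_i}$ translates to the left. We identify $\pi$ with its group of inner automorphisms. Then $g\tau_Ug^{-1}=\tau_{gU}$, and $\tau_U$ commutes with $\tau_V$ if $U$ and $V$ commute. If $U,U'$ are the two regions bounded by $\ell$, then $\tau_U^N\tau_{U'}^{-N}=c_\ell^{\pm N}$.

Fix $N\in\Z$, and write an element of $G$ as a word in elements of $\pi$ and letters $e_U$. Replace each $e_U$ by $\tau_U^N$ if it is preceded by an even number of letters of the same type, and by $\tau_U^{-N}$ otherwise. This respects the defining relations of $G$, so it defines a map $\Psi_N:G\to{\rm Aut}(\pi)$. In an element of $\Gamma$ each type occurs an even number of times. Therefore $\Psi_N$ is a homomorphism on $\Gamma$.

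For $w\in G$ and $g\in\pi$ we have
\begin{equation}\label{psi}
\Psi_N(wgw^{-1})=\Psi_N(w)(g),\qquad \Psi_N(w\mu_\ell w^{-1})=\Psi_N(w)(c_\ell)^{\pm N}.
\end{equation}
Thus $\Psi_N$ restricts to a retraction $\Delta\to\pi$. We denote it by $g\mapsto g_N$ and we call $K_N$ its kernel.

\begin{lemma}\label{filling}
The group $K_N$ is generated by the elements $w\mu_\ell c_\ell^{\mp N}w^{-1}$, with the signs given by~\eqref{psi}. For each nontrivial $g\in\Delta$, one has $g_N\neq1$ for $N$ large enough.
\end{lemma}
\pf These elements generate a subgroup $K<K_N$ which is normal in $\Gamma$. For $g\in\pi$ we have $e_Uge_U=(e_Ue_{gU})g$, and $e_Ue_{gU}$ is a product of elements $\mu_\ell^{\pm1}$. Hence $(we_U)\pi(we_U)^{-1}\subset(w\pi w^{-1})K$. By induction all conjugates of $\pi$ lie in $\pi K$. So $\Delta=\pi K$, which forces $K=K_N$.

The group $\Gamma/K_N$ is therefore a Dehn filling of $\Gamma$, and for large $N$ its filling kernels avoid any given finite set of nontrivial elements. Such fillings are eventually injective on every finite subset of $\Gamma$~\cite[Theorem 1.1]{Osin}.\eop

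\section{Subgroups with sparse involutions}\label{scovers}

For $H<\Gamma$, let $I(H)$ be the subgroup generated by the involutions of $H$. This section is devoted to the following result, on which all our theorems rest.

\begin{prop}\label{key}
Let $\mathcal E\subset\Delta-\{1\}$ be finite. There are finite index subgroups $H_k<\Gamma$ and numbers $\nu_k\to\infty$ with the following properties.
\begin{enumerate}
\item No $\Gamma$-conjugate of an element of $\mathcal E$ is a product of two involutions of $H_k$.
\item For every $w\in G$ and every line $\ell$, the group $w^{-1}H_kw\cap\Pi_\ell$ contains an involution. If its translation subgroup $\Lambda$ has rank two, then $\nu_k^{-1}\Lambda$ tends to the lattice $\Z^2$, uniformly in $w$ and $\ell$.
\item The group $I(H_k)$ contains $K_N$ for some $N=N_k$. The quotient $H_k/I(H_k)$ is an extension of a finite index subgroup of $Q$ by a surface group.
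\end{enumerate}
\end{prop}

\subsection{Some $p$-adic representations}

For a prime $p\ge5$, let $\mathcal G<{\rm GL}_2(\Z_p)$ be the group of matrices of determinant $\pm1$ which are congruent to $\left(\begin{smallmatrix}\pm1&*\\0&1\end{smallmatrix}\right)$ modulo $p$. It acts by homographies on $\Z_p$ and on each $\Z/p^i\Z$.

Let $c=1+u\in\mathcal G$ have determinant $1$. Then $u^2\equiv0\bmod p$, and the valuation of $i!$ is at most $(i-1)/4$. So $u^i/i!$ is divisible by $p$ for $i\ge2$, and it tends to $0$. Consequently
\begin{equation}\label{power}
c^t=\sum_{i\ge0}\binom ti u^i\end{equation}
is a power series in $t$ with integral coefficients tending to $0$, and $c^t\equiv1+tu\bmod pt$. If $c$ acts modulo $p$ as the translation by a unit $\beta$, then $c^t(x)\equiv x+t\beta\bmod pt$. In this case {\it $c$ acts as a single cycle on every $\Z/p^i\Z$}.

\begin{lemma}\label{rho}
There are a prime $p\ge5$ and a homomorphism $\rho_0:\pi\to\mathcal G$ such that each $\rho_0(c_\ell)$ acts modulo $p$ as a nontrivial translation, and ${\rm tr}\,\rho_0(g)\neq2$ for all $g\neq1$.
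\end{lemma}
\pf Present $\pi$ as in~\eqref{pres}. Choose integers $a_i^0$, and then $p$, so that modulo $p$ the action~\eqref{affine} sends $r_1\cdots r_{2m-2}$ and all the $c_\ell$ to nontrivial translations. For $i<2m$ put
$$R_i=\begin{pmatrix}-1&a_i\\ b_i&1\end{pmatrix},\qquad R_1\cdots R_{2m-2}=\begin{pmatrix}A&B\\ C&D\end{pmatrix}.$$
Take $a_1,\ldots,a_{2m-1},b_1,\ldots,b_{2m-2}\in\Z_p$ algebraically independent over $\mathbb Q$, with $a_i\equiv a_i^0$ and $b_i\equiv0\bmod p$. Then $B$ is a unit, and we set
$$b_{2m-1}=(A-D-Ca_{2m-1})/B\in p\Z_p.$$
This equation says that $R_1\cdots R_{2m-1}$ has trace zero. Dividing $R_i$ by the square root of $1+a_ib_i$ which lies in $1+p\Z_p$, we get a homomorphism $\rho_0:\pi\to\mathcal G$.

For $g\in\pi$, the quantity ${\rm tr}^2/\det$ of $\rho_0(g)$ is a rational function over $\mathbb Q$ of our parameters. A generic conjugate in ${\rm PGL}_2(\mathbb C)$ of the Fuchsian representation of $\pi$ is given by the same formulas, for some complex values of the parameters. It is faithful and has no parabolic element. So for $g\ne1$ this rational function is not the constant $4$.\eop

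Let $\mathcal R$ be the set of homomorphisms $\rho:\pi\to\mathcal G$ which are congruent to $\rho_0$ modulo $p$ and satisfy ${\rm tr}\,\rho(g)\neq2$ for all $g\neq1$. We give it the $p$-adic topology. By~\eqref{quake} and~\eqref{power}, if $p$ divides $N$, $\rho\in\mathcal R$ and $w\in\widetilde W$, then
\begin{equation}\label{close}
\rho\circ\Psi_N(w)\in\mathcal R\quad\text{and}\quad\rho\circ\Psi_N(w)\equiv\rho\bmod N\Z_p.
\end{equation}

\begin{lemma}\label{series}
For each $g\in\Delta$ there are continuous functions $\phi_i:\mathcal R\to\Z_p$, tending uniformly to $0$, such that for all $N\in\Z$ and $\rho\in\mathcal R$,
$${\rm tr}\,\rho(g_N)-2=\sum_{i\ge0}\phi_i(\rho)N^i.$$
\end{lemma}
\pf Consider the ring of power series in $t$ whose coefficients are continuous functions $\mathcal R\to\Z_p$ tending uniformly to $0$. The matrices over this ring which are congruent to $\left(\begin{smallmatrix}\pm1&*\\0&1\end{smallmatrix}\right)$ modulo $p$ form a group. By the estimates preceding~\eqref{power}, those with sign $+$ are stable under $c\mapsto c^{\pm t}$. By~\eqref{quake} and~\eqref{psi}, $\rho(g_N)$ is obtained from the $\rho(r_i)$ by a fixed finite sequence of products and of powers with exponent $\pm N$. These powers are only applied to matrices with sign $+$.\eop

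\subsection{Proof of Proposition~\ref{key}}

We first choose a representation. Let $g\in\mathcal E$ and let $\mathcal V\subset\mathcal R$ be a nonempty open set. By Lemma~\ref{filling} and the definition of $\mathcal R$, the functions $\phi_i$ attached to $g$ do not all vanish on $\mathcal V$. Let $\phi_d$ be the first which does not. After shrinking $\mathcal V$, its valuation is a finite constant $v$ on $\mathcal V$. We do this successively for all $g\in\mathcal E$.

Pick $\rho\in\mathcal V$. Take $j\ge1$ larger than all the numbers $v$, and such that $\mathcal V$ contains every $\rho'\in\mathcal R$ congruent to $\rho$ modulo $p^j$. For such a $\rho'$, and for $N$ of valuation $j$, the valuation of ${\rm tr}\,\rho'(g_N)-2$ is exactly $v+jd$. Let $k$ be larger than $j$ and than all the numbers $v+jd$, and set
$$\nu_k=p^k,\qquad N=p^k+p^j,\qquad n=p^{2k}.$$

The group $\pi$ acts on $\Z/n\Z$ through $\rho$. Each $c_\ell$ acts as an $n$-cycle, and each involution has exactly one fixed point. Hence the stabilizer $\pi'$ of $0$ has index $n$ and is its own normalizer. We define a finite index subgroup of $\Gamma$ by
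$$H=H_k=\{\gamma\in\Gamma:\Psi_N(\gamma)(\pi')=\pi'\}.$$
It satisfies $H\cap\Delta=\{g\in\Delta:g_N\in\pi'\}$.

To prove (1), let $\sigma$ be an involution of $H$. It is conjugate into $\pi$, so $\sigma_N$ is an involution. Modulo $n$, the matrix $\rho(\sigma_N)$ is thus lower triangular with diagonal $(-1,1)$. A product of two such matrices has trace $2$ modulo $n$. On the other hand, let $g\in\mathcal E$ and $\gamma=hw\in\Gamma$, with $h\in\pi$ and $w\in\widetilde W$. Then
$${\rm tr}\,\rho\big((\gamma g\gamma^{-1})_N\big)={\rm tr}\,\rho'(g_N),\qquad\text{where }\rho'=\rho\circ\Psi_N(w).$$
By~\eqref{close} and the choice of $k$, this trace is not $2$ modulo $n$.

To prove (2), let $w\Pi_\ell w^{-1}$ act on $\Z/n\Z$ through $g\mapsto\rho(g_N)$. By~\eqref{psi} and~\eqref{close}, the element $wc_\ell w^{-1}$ acts modulo $p$ as a nontrivial translation. Hence it acts as an $n$-cycle, and we obtain the standard action of the dihedral group of order $2n$. As $n$ is odd, the stabilizer of $0$ contains an involution. In the rank two case,
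$$\Lambda=\{(x,y)\in\Z^2:\pm Nx+y\equiv0\bmod n\}.$$
This lattice has the basis $(\mp1,p^k+p^j)$, $(\pm(p^k-p^j),p^{2j})$, which gives the convergence.

By (2), each group $H\cap w\Pi_\ell w^{-1}$ is generated by involutions. So $K_N<I(H)$ by Lemma~\ref{filling}. It follows that $(H\cap\Delta)/I(H)$ is the quotient of $\pi'$ by the subgroup generated by its involutions. This is the fundamental group of the surface underlying $\Hy^2/\pi'$. By the Riemann--Hurwitz formula, that surface has genus $(m-2)(n-1)/2\ge2$. This proves (3).\eop

\section{Bundles of pinched negative curvature}\label{smetric}

Here we prove Theorem~\ref{thA}. Throughout the section, $L=L^+$ consists of the five sides of $\mathsf P$. It is a cycle of length five, so $W_L$ is the reflection group of a second right-angled pentagon $\mathsf P'$.

\subsection{A hyperbolic orbifold and its fillings}\label{stop}

Let $f_a$, for $a\in L$, be the reflections in the sides of $\mathsf P$, and let $W_{\mathsf P}$ be the group they generate. Let $e_a$ be the generator of $\widetilde W$ attached to the region of type $a$ containing the interior of $\mathsf P$. The stabilizer of this region is generated by the $f_b$ with $b\neq a$, and two regions which intersect share a tile. Hence $\widetilde W\rtimes W_{\mathsf P}$ is the right-angled Coxeter group on the ten generators $e_a,f_a$, in which the noncommuting pairs are
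$$\{e_a,e_b\}\ \ (a\cap b\neq\emptyset),\qquad\{f_a,f_b\}\ \ (a\cap b=\emptyset),\qquad\{e_a,f_a\}.$$
These pairs form the Petersen graph. So this is the reflection group of the finite volume right-angled polytope $\mathsf P^4\subset\Hy^4$ with ten facets and five ideal vertices~\cite{PV}. Each ideal vertex lies on six facets: $e_a$ and its two neighbors in $\mathsf P'$, and $f_a$ and its two neighbors in $\mathsf P$.

Thus $G$ is a lattice whose cusp groups are the conjugates of the $P_\ell$. On a horosphere, $\mu_\ell$, $c_\ell$ and a generator of $\Phi_\ell\simeq\Z$ act as orthogonal translations. Each involution of $\Gamma$ is a half-turn about a plane.

Let $H=H_k$ be given by Proposition~\ref{key}. Since $\Lambda$ has odd index $n$, the intersection of $H$ with a cusp group is again a direct product. So each cusp of the orbifold $\mathcal O=\Hy^4/H$ has a cross-section isometric to
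$$\Sigma_k\times S^1,\qquad\Sigma_k=\R^2/(\Lambda\rtimes\{\pm1\}).$$
The flat orbifold $\Sigma_k$ is a sphere with four cone points. The space underlying $\mathcal O$ is therefore a smooth manifold with ends of the form $S^2\times S^1\times\R$.

Let $X$ be the closed manifold obtained by truncating these ends and gluing in copies of $B^3\times S^1$. Its diffeomorphism type does not depend on the gluing, because every diffeomorphism of $S^2\times S^1$ extends over $B^3\times S^1$~\cite{LaP}.

\begin{prop}\label{bundle}
The manifold $X$ is a surface bundle over a surface, with base and fiber of genus at least $2$.
\end{prop}
\pf We use the same letters for reflections and for sides. The five squares $e_a\times f_a$ are pairwise disjoint faces of $\mathsf P'\times\mathsf P$. Truncating them produces a simple polytope with the same face lattice as $\mathsf P^4$ truncated at its ideal vertices; compare~\cite{Mar}. The two polytopes are then diffeomorphic as manifolds with corners~\cite{Dav}.

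Let $B=\Hy^2/Q$. It follows that the compact core of $\Hy^4/\Gamma$ is the complement in $B\times F$ of finitely many disjoint sets $\gamma\times(-1,1)\times D$. Here $\gamma\subset B$ is a closed geodesic lying over a side $e_a$, and $D\subset F$ is a disc around a segment lying over $a$. The group $\Pi_\ell$ corresponds to the orbifold group of $\partial([-1,1]\times D)$, and the product filling kills $\mu_\ell$.

Cut $B\times F$ along each $\gamma\times\{0\}\times D$, and reglue by the power $\pm N$ of a half-twist supported in $D$. The result is an orbifold $E$ which is still an $F$-bundle over $B$ and contains the same core. The filling now kills $\mu_\ell c_\ell^{\mp N}$. For the right choice of signs, Lemma~\ref{filling} gives $\pi_1^{\rm orb}(E)=\Gamma/K_N$.

The cover of $E$ defined by $H/K_N$ is a bundle over a finite cover of $B$, with fiber $\Hy^2/\pi'$. Its underlying manifold is a surface bundle. The preimage of $D$ in a fiber is a dihedral cover of $D$, which is again a disc. So this bundle is the core of $\mathcal O$ with copies of $B^3\times S^1$ attached.\eop

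\subsection{The metric}

We fix a smooth function $\beta:\R\to[1,2]$ which equals $2$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. The construction depends on large parameters $T$, $T'$ and $k$, {\it chosen in this order}. Define $R$ by $\sinh R=e^{T+T'}$.

Take a $\Gamma$-invariant family of disjoint horoballs, one for each parabolic point, and shrink each of them by the distance $R$. If the plane of an involution comes within $R$ of a shrunken horoball, then the involution preserves this horoball. Consider the pairs of distinct involutions of $\Gamma$ whose planes both come within $R$ of some point outside the shrunken horoballs. By cocompactness they form finitely many conjugacy classes. We let $\mathcal E$ represent their products, and we apply Proposition~\ref{key}. Outside the horoballs, the $R$-neighborhoods of the planes of the involutions of $H$ are then disjoint.

\medskip
{\it Smoothing the singular locus.} Near a singular plane the metric of $\mathcal O$ is
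$$dr^2+\cosh^2\!r\;g_{\Hy^2}+\sinh^2\!r\;d\theta^2,\qquad\theta\in\R/\pi\Z,$$
where $\pi$ is here the real number. As in~\cite{GT}, we multiply the last term by $\lambda^2$, with
$$\lambda=\beta\Big(\frac{\log\sinh r-T'}{T}\Big).$$
Near $r=0$ we have $\lambda=2$, so the new metric is smooth and hyperbolic there. It is unchanged for $r\ge R$.

The new metric is a warped product over a half-space of $\Hy^3$, with warping function $f=\lambda\sinh r$. The eigenvalues of its curvature operator are $-1$ and those of $-{\rm Hess}(f)/f$. On this half-space ${\rm Hess}(\sinh r)=\sinh r\cdot g_{\Hy^3}$. Hence the curvature is $-1+O(1/T)$ for {\it any} function $\lambda$ with values in $[1,2]$ which is constant on $\{r\le1\}$ and has gradient and Hessian of size $O(1/T)$.

\medskip
{\it Entering a cusp.} Rescale $\Sigma_k$ by $\nu_k^{-1}$ and let $h$ be the rescaled flat metric. As $k\to\infty$ it converges to one of finitely many limits, which depend only on $\Gamma$. The cusp is isometric to
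$$dt^2+e^{2t}(h+du^2),\qquad t\le t_k,$$
where $u$ is a coordinate on $S^1$ and $t_k\to\infty$. If $s$ is the $h$-distance to a cone point, then $\sinh r=e^ts$.

Put $t_*=T'+2T$, and take $k$ so large that $t_k>t_*+1$. For $t\ge t_*$, the modification above takes place in the four disjoint discs $\{s\le e^{-T}\}$. Let $\eta$ be a nondecreasing smooth function, equal to $t_*$ for $t\le t_*$ and to $t$ for $t\ge t_*+1$, with derivatives bounded independently of the parameters. In the cusp we use
$$\lambda=\beta\Big(\frac{\eta(t)+\log s-T'}{T}\Big).$$
The functions $t$ and $\log s$ have bounded gradient and Hessian on $\{r\ge1\}$. So the curvature is still $-1+O(1/T)$ for $t\ge t_*$.

For $t\le t_*$ the metric has become $dt^2+e^{2t}(h_T+du^2)$. Here $h_T$ is the smooth metric on $S^2$ which equals
$$ds^2+\beta(2+T^{-1}\log s)^2s^2d\theta^2$$
near the four points, and $h$ elsewhere. {\it It does not depend on $T'$.} After suitable identifications of the spheres, it converges smoothly as $k\to\infty$.

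\medskip
{\it Closing the cusp.} Choose a smooth family of metrics $h(x)$ on $S^2$ with $h(x)=h_T$ for $x\ge1$ and $h(x)=\frac14g_{S^2}$ for $x\le\frac12$. We take it by linear interpolation, so that it converges as $k\to\infty$. As in~\cite{FJ}, for $T'/4\le t\le t_*$ we use the metric
$$dt^2+e^{2t}\big(h(t/T')+du^2\big).$$
On this range, the slices have curvature $O(e^{-T'/2})$. Their shape operator differs from the identity by $O(1/T')$, together with its derivatives. By the Gauss, Codazzi and Riccati equations, the curvature tends to $-1$ as $T'\to\infty$, uniformly for large $k$.

Finally, for $t\in[T'/4-1,T'/4]$ we interpolate with the hyperbolic metric
$$dt^2+\sinh^2\!t\;g_{S^2}+4\cosh^2\!t\;du^2.$$
The two metrics differ there by a relative error $O(e^{-T'/2})$ in the $C^2$ norm. The last metric closes up smoothly at $t=0$ to give $B^3\times S^1$.

We have built a smooth metric on $X$ whose curvature is as close to $-1$ as we wish. After rescaling, and in view of Proposition~\ref{bundle}, this proves Theorem~\ref{thA}.\eop

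\section{Convex cocompact Coxeter groups}\label{shyp}

We return to a general graph $L$. We first prove Proposition~\ref{relhyp}. We then give a coarse version of Section~\ref{smetric}, which yields Theorem~\ref{thC}, and finally choose a graph for Theorem~\ref{thB}.

\subsection{Relative hyperbolicity}\label{srelhyp}

A {\it flat rectangle} in a ${\rm CAT}(0)$ cube complex is a grid $I\times J$ which is isometrically embedded in the $1$-skeleton. We use the following criterion~\cite[Theorems 4.1 and 5.7]{Gen}.

\begin{main}[Genevois]\label{genevois}
Let a group act properly and cocompactly on a ${\rm CAT}(0)$ cube complex, preserving a locally finite family of convex subcomplexes. Assume that:
\begin{enumerate}
\item[(a)] the number of hyperplanes crossing two distinct members of the family is uniformly bounded;
\item[(b)] once the members are coned off, the flat rectangles whose two sides are long enough have uniformly bounded diameter.
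\end{enumerate}
Then the group is hyperbolic relative to the stabilizers of the members.
\end{main}

Let $C$ be the cube complex dual to the lines whose type is in $L$. These lines fill, so $\pi$ acts properly and cocompactly on $C$~\cite{Sag}. A vertex $v$ chooses a side of each of these lines, and hence a region $U_a(v)$ of each type $a$. We let $C_U$ be the convex subcomplex of vertices which choose $U$. For any line $\ell$, we let $C_\ell$ be the convex subcomplex of vertices which choose the side containing $\ell$ for each line disjoint from $\ell$. The family $(C_\ell)$ is locally finite, because a point far from $\ell$ is separated from it by many lines of the pentagon tiling.

\begin{lemma}\label{coarse}
\begin{enumerate}
\item There is $M$ with the following property. Let each of $X_1,X_2,X_3$ be a line or the closure of a region. If $M$ distinct lines meet all three, then $X_1\cap X_2\cap X_3$ contains a complete geodesic.
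\item Given $r$, there is $r'$ with the following property. Let $U,U'$ be independent. The set of vertices within $r$ of both $C_U$ and $C_{U'}$ lies within $r'$ of $C_{\ell(U,U')}$ if this line exists, and has diameter at most $r'$ otherwise.
\end{enumerate}
\end{lemma}
\pf If two of the $X_i$ are at distance at least $1$, the lines meeting both pass through one ball of bounded radius, so their number is bounded. Otherwise, by hyperbolicity, each line meeting all three passes through the set $\Omega$ of points which are uniformly close to all three. There are finitely many orbits of such triples. The intersection of the three stabilizers acts cocompactly on $\Omega$. If it is finite, boundedly many lines meet $\Omega$. If it is infinite, it contains a translation, whose axis lies in each $X_i$.

For (2), there are again finitely many orbits of pairs to consider, and the intersection of the two stabilizers acts cocompactly on the set in question. By Lemma~\ref{regions}, this intersection is finite unless $\ell(U,U')$ exists, and it then preserves that line.\eop

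Let $Z$ be the cube complex with vertex set $\widetilde W\times C^{(0)}$ and the following labeled edges. A {\it vertical} edge joins $(w,v)$ to $(w,v')$ when $v,v'$ are adjacent; its label is the line separating them. A {\it horizontal} edge joins $(w,v)$ to $(we_U,v)$ when $v\in C_U$; its label is $U$. We fill in the cubes that these edges span in the product of the Davis complex of $\widetilde W$ with $C$.

The link of $(w,v)$ is the flag complex obtained from the join of $L$ with the link of $v$ by deleting the edges between an arc and the lines of that type. The fibers of $Z$ over the Davis complex are nonempty convex subcomplexes of $C$. Hence $Z$ is ${\rm CAT}(0)$. The group $G$ acts on it properly and cocompactly, and $\widetilde W$ preserves the labels.

Parallel edges have the same label. The two labels of a square meet in $\Hy^2$, and they commute if both are regions. The vertices $(w,v)$ with $v\in C_\ell$ and $w\in\langle e_U:U\in S_\ell\rangle$ span a convex subcomplex $Z_\ell$ with stabilizer $P_\ell$. We apply Theorem~\ref{genevois} to the family of all $wZ_\ell$, $w\in\widetilde W$.

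The preimage in $Z$ of a hyperplane of the Davis complex is a single hyperplane. So the horizontal labels of a geodesic spell a reduced word. If no two of them are independent, the geodesic has at most two horizontal edges. Consequently, {\it among the labels of a geodesic $J$ of length $3M+3$ there are two independent regions or $M$ distinct lines}.

\medskip
{\it Proof of (a).} If many hyperplanes cross both $wZ_\ell$ and $w'Z_{\ell'}$, there is a flat rectangle $I\times J$ with $|J|=3M+3$, having one copy of $J$ in each of them. (The side $I$ may be a point.) Suppose that $J$ has independent labels $U,U'$. Then $\ell=\ell(U,U')=\ell'$, and the horizontal labels of $I$ lie in $S_\ell$ by Lemma~\ref{regions}. Suppose instead that $J$ has $M$ lines as labels. They meet $\ell$, $\ell'$ and every label of $I$, and Lemma~\ref{coarse}(1) gives the same two conclusions. In both cases $wZ_\ell=w'Z_{\ell'}$.

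\medskip
{\it Proof of (b).} It suffices to show the following. If $I\times J$ is flat and $|J|=3M+3$, then $I$ has bounded length or lies at bounded distance from some $wZ_\ell$.

Suppose first that $J$ has independent labels $U,U'$. The projection of $I$ to $C$ stays within $|J|$ of $C_U$ and of $C_{U'}$. If $\ell=\ell(U,U')$ exists, Lemmas~\ref{regions} and~\ref{coarse}(2) put $I$ close to some $wZ_\ell$. If it does not, they show that $I$ has at most one horizontal edge and a bounded projection. So $I$ has bounded length.

Suppose now that $J$ has $M$ lines as labels. By Lemma~\ref{coarse}(1), all the vertical labels of $I$ are equal. So $I$ projects into a single edge of $C$. If $I$ has no pair of independent labels, its length is at most $5$. If it has such a pair $V,V'$, Lemma~\ref{coarse}(1) shows that $\ell=\ell(V,V')$ exists and that all horizontal labels of $I$ lie in $S_\ell$. By Lemma~\ref{coarse}(2), $I$ is close to some $wZ_\ell$.

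This completes the proof of Proposition~\ref{relhyp}.\eop

\subsection{Killing the involutions}

We will use Gromov's local-to-global principle, in the form proved by Papasoglu~\cite{Pap}; see also~\cite[Appendix A]{Oll}.

\begin{main}[Gromov, Papasoglu]\label{local}
For every $K$ there is $A$ with the following property. Suppose that, in a simply connected simplicial complex, each edge loop of area at most $A$ has area at most $K$ times its length. Then the $1$-skeleton is hyperbolic.
\end{main}

\begin{prop}\label{hypquot}
For a suitable set $\mathcal E$ and for $k$ large, the group $H_k/I(H_k)$ is hyperbolic.
\end{prop}
\pf Consider the cusped graph of Groves and Manning~\cite{GM}. It is obtained from a Cayley graph of $\Gamma$ by attaching a combinatorial horoball to each peripheral coset. It is locally finite and hyperbolic. Let $Y$ be the second barycentric subdivision of its Rips complex, for a large parameter.

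The complex $Y$ is simply connected and has a linear isoperimetric inequality. An involution $\sigma$ moves the midpoint of a geodesic $[y,\sigma y]$ by a bounded amount. So it has a fixed vertex at distance $O(d(y,\sigma y))$ from any vertex $y$. Here and below, the implied constants depend only on $\Gamma$ and $Y$.

Let $H=H_k$ and $I=I(H)$. The quotient $Y/I$ is a simplicial complex. It is simply connected, because $I$ is generated by elements which have fixed points. Let $\omega$ be a loop of length $l$ in $Y/I$, and lift it to a path from $y$ to $gy$, with $g\in I$. Consider the following condition:
\begin{quote}
$(*)$ $g$ is a product of at most two involutions of $H$, each of which moves $y$ by $O(l)$.
\end{quote}
If $(*)$ holds, we can join $gy$ back to $y$ through fixed vertices, by a path of length $O(l)$ whose projection is a concatenation of backtracks. Then $\omega$ has area at most $Kl$, with $K$ independent of $\mathcal E$ and $k$.

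Let $A$ be given by Theorem~\ref{local}. Consider the pairs of distinct involutions of $\Gamma$ which both have a fixed point within $5A$ of some vertex at distance at most $2A$ from the Cayley graph. They form finitely many conjugacy classes, and we let $\mathcal E$ represent their products. It remains to check $(*)$ when $\omega$ has area and length at most $A$. We may assume that $A$ is large.

Suppose first that $y$ is within $2A$ of the Cayley graph. At most one involution $\sigma\in H$ has a fixed point within $5A$ of $y$; put $\sigma=1$ if there is none. The map $Y/\langle\sigma\rangle\to Y/I$ is a local isomorphism on the image of this ball. The loop $\omega$ can be contracted through based loops of length at most $4A$, and this contraction lifts to $Y/\langle\sigma\rangle$. So $gy\in\{y,\sigma y\}$, and we may take $g\in\{1,\sigma\}$.

Otherwise the lifted path stays in one horoball. Its stabilizer meets $I$ in $H\cap\Pi$, where $\Pi$ is a conjugate of some $\Pi_\ell$. So $g\in H\cap\Pi$, and we may assume that $g$ is a nontrivial translation. By Proposition~\ref{key}(2), for large $k$ the covering radius of $\Lambda$ is bounded by a constant times the length of its shortest vector. (In rank one this is automatic.) Hence, at the point of the peripheral coset below $y$, some involution $\sigma\in H\cap\Pi$ has displacement at most a constant times that of $g$. It follows that $\sigma$ moves $y$ by $O(l)$. Now $g=\sigma\cdot(\sigma g)$ satisfies $(*)$.

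So $Y/I$ is hyperbolic. It is equivariantly quasi-isometric to a cusped graph for $H/I$, relative to the images of the peripheral subgroups. These images are isomorphic to finite index subgroups of the free groups $\Phi_\ell$. Thus $H/I$ is hyperbolic relative to hyperbolic groups, and it is hyperbolic.\eop

\noindent{\it Proof of Theorem~\ref{thC}.} Suppose that $L$ contains the sides of $\mathsf P$. By Propositions~\ref{key}(3) and~\ref{hypquot}, a torsion-free finite index subgroup of $W_L$ has a hyperbolic extension by a surface group. By~\cite[Theorem 1.2]{FM}, the monodromy is injective with convex cocompact image.

In general, add the five sides to obtain a graph $L'$. The group $W_L$ is a retract of $W_{L'}$, so it is undistorted. An undistorted subgroup of a convex cocompact group is convex cocompact.\eop

\subsection{A graph with nineteen vertices}

Number the cone points of $O$ cyclically by $\Z/5\Z$, and call the two pentagons of $O$ upper and lower. Let $s_i$ be the side joining $i+2$ and $i+3$. For $i\in\Z/10\Z$, let $d_i$ be the diagonal joining $i-1$ and $i+1$. It is drawn in the upper pentagon if $i$ is even, and in the lower one if $i$ is odd.

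Write $(i\,|\,ab\,|\,j)$ for the arc which goes from $i$ across the upper pentagon to the side with endpoints $a,b$, and then across the lower pentagon to $j$. Put
$$x=(3\,|\,12\,|\,0),\quad x'=(0\,|\,34\,|\,2),\quad y=(1\,|\,34\,|\,2),\quad y'=(3\,|\,12\,|\,4).$$
Let $L$ be the graph on these nineteen arcs. Two of them are disjoint exactly when they have no common endpoint and their chords do not cross. Among the first fifteen, the edges are $s_is_{i+2}$, $d_id_{i+1}$ and $d_is_i$.

We order the vertices as $v_1,\ldots,v_{19}$. The first six are $s_0,s_2,s_3,d_0,d_5,d_2$, and they span a tree. The others come in three blocks. Each is listed with its earlier neighbors:
$$\begin{array}{l}
d_3\,(d_2,s_3),\quad d_1\,(d_0,d_2),\quad d_4\,(d_3,d_5),\quad s_1\,(d_1,s_3),\quad s_4\,(s_1,s_2,d_4);\\[2pt]
d_6\,(d_5,s_1),\quad d_7\,(d_6,s_2),\quad d_8\,(d_7,s_3),\quad d_9\,(d_8,d_0,s_4);\\[2pt]
x\,(d_0,d_3),\quad x'\,(d_2,d_5),\quad y\,(x,s_2),\quad y'\,(y,x',s_3).
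\end{array}$$
There are $34$ edges, so $\chi(W_L)=1-\frac{19}2+\frac{34}4=0$.

\begin{prop}\label{betti}
The first $\ell^2$-Betti number of $W_L$ is zero.
\end{prop}
\pf Let $W_i$ be generated by $v_1,\ldots,v_i$. Let $\mathcal U_i$ be the algebra of operators affiliated to its von Neumann algebra, and put $\mathcal U=\mathcal U_{19}$. We use the following standard facts~\cite{Luck,PT}. The first $\ell^2$-Betti number $b_i$ of $W_i$ is the dimension of $H^1(W_i,\mathcal U_i)$, and also that of $H^1(W_i,\mathcal U)$. These modules are finitely generated and projective, and an injection between two such modules of the same dimension is onto. We view cocycles as affine actions. In such an action, an infinite dihedral subgroup has exactly one fixed point.

Two neighbors of a vertex $v$ generate an infinite dihedral group which commutes with $v$. Hence:
\begin{quote}
(F) {\it A generator fixes any point which is fixed by two of its neighbors.}
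\end{quote}
So the restriction maps are injective, and $b_i$ is nonincreasing for $i\ge6$. The group $W_6$ is virtually free, with $b_6=-\chi(W_6)=\frac34$. All the $b_i$ lie in $\frac14\Z$, by the Atiyah conjecture for right-angled Coxeter groups~\cite{LOS}. It is therefore enough to show the following: if $v_{i+1},\ldots,v_j$ is one of the three blocks and $b_j=b_i$, then $b_i=0$.

Under this assumption, every cocycle $W_i\to\mathcal U_i$ extends to $W_j$. By (F) and induction, its restriction to $W_h$ takes values in $\mathcal U_h$, for $i\le h\le j$. The fixed point of two noncommuting generators of $W_h$ then lies in $\mathcal U_h$. For $h>i$, the generator $v_h$ fixes at most one point of $\mathcal U_{h-1}$. Indeed $v_h\notin W_{h-1}$, so $v_h\xi=\xi$ has no nonzero solution $\xi\in\mathcal U_{h-1}$. Combined with (F), this gives:
\begin{quote}
(B) {\it For $i<h\le j$, the generator $v_h$ fixes exactly one point of $\mathcal U_{h-1}$, and all its earlier neighbors fix this point.}
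\end{quote}
Let $q$ be the point given by (B) for $v_j$.

In the first block, $q$ is fixed by $s_1,s_2,d_4$. The last two precede $s_1$, so (B) applies to $s_1$, and $d_1,s_3$ fix $q$. Being fixed by $s_2$ and $s_3$, the point $q$ lies in $\mathcal U_6$. By (B) for $d_4$ and $d_1$, it is fixed by $d_5,d_0,d_2$.

In the second block, $q$ is fixed by $d_8,d_0,s_4$, so it lies in $\mathcal U_{11}$. By (B) for $d_8$, $d_7$ and $d_6$, it is fixed by $s_3,s_2,s_1,d_5$. By (F) it is fixed by $d_1$, and then by $d_2$.

In the third block, $q$ is fixed by $y,x',s_3$. The last two precede $y$, so $x$ and $s_2$ fix $q$, and $q\in\mathcal U_{15}$. By (B) for $x$ and $x'$, it is fixed by $d_0,d_2,d_5$.

In each case $q$ is fixed by $s_2,s_3,d_0,d_2,d_5$. By (F) it is fixed by $s_0$, and then by all of $W_i$. So the cocycle is a coboundary, and $b_i=0$.\eop

\noindent{\it Proof of Theorem~\ref{thB}.} The group $W_L$ is virtually RFRS~\cite{Agol}. By Kielak's theorem~\cite{Kie}, an infinite finitely generated virtually RFRS group with vanishing first $\ell^2$-Betti number virtually maps onto $\Z$ with finitely generated kernel. Together with Theorem~\ref{thC}, this gives a finite index subgroup $Q'<Q$ which is convex cocompact in some $\mcg(S)$, and an exact sequence
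$$1\longrightarrow F_0\longrightarrow Q'\longrightarrow\Z\longrightarrow1$$
with $F_0$ finitely generated and infinite.

The group $Q'$ has a finite $2$-dimensional classifying space of Euler characteristic zero. In this situation a finitely generated kernel is free~\cite{Koc}. The group $F_0$ is purely pseudo-Anosov, since $Q'$ is. If it were convex cocompact, it would be undistorted, and hence quasiconvex, in the hyperbolic group $Q'$. This is impossible for an infinite normal subgroup of infinite index.\eop

\section{Further remarks}\label{sremarks}

A surface bundle over a surface with fiber of genus at least $2$ is symplectic~\cite{Thu}. So Theorem~\ref{thA} provides closed symplectic $4$-manifolds whose curvature is arbitrarily close to $-1$. For small $\varepsilon$ they are not homotopy equivalent to K\"ahler surfaces~\cite{Her}. In particular they are not Kodaira fibrations, and our method does not decide whether a Kodaira fibration can carry a Riemannian metric of negative curvature. It also gives no explicit bound on the genus of the base or of the fiber.

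Let $F_0<Q'$ be as in the proof of Theorem~\ref{thB}. The extension $\pi_1(S)\rtimes F_0$ has a finite $3$-dimensional classifying space. It embeds in the hyperbolic extension of $Q'$, so it contains no Baumslag--Solitar group. By~\cite[Theorem 1.2]{FM} it is not hyperbolic. Non-hyperbolic subgroups of hyperbolic groups with a finite classifying space were first found by Italiano, Martelli and Migliorini~\cite{IMM}, with fibers of hyperbolic $5$-manifolds. We see that they also occur among surface-by-free groups.

\end{document}
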